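# Hecke equivariant sheaves on Siegel moduli spaces come from $p$-divisible groups

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $k$ be an algebraic closure of $\mathbb F_p$. Let $S$ be the Siegel moduli scheme of genus $g\ge 2$ over $W_m(k)$ and let $A$ be its universal abelian scheme. We prove a superrigidity theorem: every coherent sheaf on $S$ that is equivariant for the prime-to-$p$ Hecke correspondences depends only on the polarized group scheme $A[p^n]$, for some $n$. For $p>2$ this identifies the stack of polarized $p$-divisible groups with the quotient of $S$ by the Hecke correspondences, with respect to maps into algebraic stacks with affine diagonal. The proof rests on a new rationality criterion for relatively perfect schemes over projective curves. We give applications to Traverso strata.

**KEY WORDS:** $p$-divisible groups, Hecke correspondences, central leaves, Igusa varieties, superrigidity, and relatively perfect morphisms.

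**MSC 2020:** 11G18, 14G17, 14G35, 14K10, 14L05, and 20H05.

## 1. Introduction

Let $p$ be a prime and let $k$ be an algebraic closure of $\mathbb F_p$. We fix integers $m\ge 1$, $g\ge 2$, and $N\ge 3$ with $p\nmid N$, as well as a compatible system of prime-to-$p$ roots of unity in $k$. Let $\Lambda:=W_m(k)$. Let $S$ be the moduli scheme over $\Lambda$ of principally polarized abelian schemes of dimension $g$ with symplectic level $N$ structure. Let $A$ be the universal abelian scheme and let $D:=A[p^\infty]$. The Hodge line bundle $\omega$ of $A$ is ample. All isomorphisms between pullbacks of $D$ or of $D[p^n]$ are required to preserve the quasi-polarizations.

Let $\pi:\tilde S\to S$ be the inverse limit over all prime-to-$p$ levels. The group $H:=\mathrm{Sp}_{2g}(\mathbb A_f^p)$ acts on $\tilde S$ from the right by automorphisms $r_h$. The cover $\pi$ is Galois, with group the principal congruence subgroup $K\subset H$ of level $N$. As $r_h$ changes $A$ by a prime-to-$p$ quasi-isogeny, we have canonical isomorphisms $\iota_h:\pi^*D\to r_h^*\pi^*D$. A subset or subscheme of $S$ is *Hecke stable* if its preimage in $\tilde S$ is $H$-stable.

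For $z\in S(k)$, the *central leaf* (or *Traverso stratum*) $C_z$ is the locus in $S_k$ where $D$ is geometrically isomorphic to $D_z$. It is Hecke stable. In [Va], Vasiu constructs formal Lie groups inside the completions of such strata. His motivation is that structures attached to $p$-divisible groups provide tools for studying Hecke operators. This principle also underlies the work on Hecke orbits ([Ch1], [Ch2], [DH]) and on generalized Hasse invariants ([Bo], [GK]).

The converse question is whether *every* structure with Hecke symmetry comes from the $p$-divisible group. For closed subsets, this is the Hecke orbit conjecture, now a theorem of Chai–Oort and of D'Addezio–van Hoften. We answer the question for coherent sheaves, and therefore for all structures that can be encoded by them.

**1.1. Definition.** A *Hecke structure* on a coherent sheaf $\mathcal F$ on $S$ is a family of isomorphisms $\theta_h:r_h^*\pi^*\mathcal F\to\pi^*\mathcal F$, with $h\in H$, such that
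$$\theta_{hh'}=\theta_h\circ r_h^*\theta_{h'}\tag{1}$$
and such that $\theta_h$ is the tautological identification for $h\in K$. Let $\mathrm{Coh}_H(S)$ be the category of coherent sheaves with a Hecke structure.

By Galois descent, $\mathrm{Coh}_H(S)$ does not depend on $N$. The group $H$ acts on $H^0(\tilde S,\pi^*\mathcal F)$ by $h\cdot e:=\theta_h(r_h^*e)$.

**1.2. The groupoid of isomorphisms.** Let $\mathcal R$ be the scheme of triples $(z,z',\iota)$, where $z,z'$ are points of $S$ and $\iota:D_z\to D_{z'}$ is an isomorphism. Let $p_1,p_2:\mathcal R\to S$ be the projections. Define $\mathcal R_n$ in the same way with $D[p^n]$ in place of $D$. Each $\mathcal R_n$ is affine and of finite type over $S\times_\Lambda S$, and $\mathcal R=\varprojlim\mathcal R_n$.

An *$\mathcal R$-structure* on $\mathcal F$ is an isomorphism $c:p_2^*\mathcal F\to p_1^*\mathcal F$ such that $c(\iota'\circ\iota)=c(\iota)\circ c(\iota')$. It has *level $n$* if it is pulled back from such a structure over $\mathcal R_n$. An $\mathcal R$-structure *induces* the Hecke structure $\theta_h:=c(\iota_h)$. Both kinds of structure are defined in the same way for $S$-schemes and for morphisms from $S$ to a stack.

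For $p>2$, let $\mathcal B_n$ be the algebraic stack over $\Lambda$ of principally quasi-polarized truncated Barsotti–Tate groups of level $n$ and height $2g$. The morphism $S\to\mathcal B_n$ is smooth and surjective, cf. [We], and $\mathcal R_n=S\times_{\mathcal B_n}S$. Thus coherent sheaves with a structure over $\mathcal R_n$ are the same as coherent sheaves on $\mathcal B_n$.

**1.3. Basic Theorem A.** *Let $p$ be any prime and let $g\ge2$.*

**(a)** *Every Hecke structure on a coherent sheaf on $S$ is induced by a unique $\mathcal R$-structure, and this structure has finite level.*

**(b)** *A morphism of coherent sheaves respects Hecke structures if and only if it respects the corresponding $\mathcal R$-structures.*

**(c)** *If $p>2$, then pullback is an equivalence of tensor categories*
$$\varinjlim_n\ \mathrm{Coh}(\mathcal B_n)\ \xrightarrow{\ \sim\ }\ \mathrm{Coh}_H(S).$$

A Hecke structure identifies fibres of $\mathcal F$ along countably many correspondences, each finite over $S$. The theorem says that these identifications extend algebraically to the groupoid $\mathcal R$, whose dimension is twice that of $S$.

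**1.4. Basic Corollary.** **(a)** *A closed subscheme $Y$ of $S$, reduced or not, is Hecke stable if and only if $p_1^{-1}(Y)=p_2^{-1}(Y)$ as subschemes of some $\mathcal R_n$.*

**(b)** *Let $Y$ be a finite $S$-scheme, or a projective $S$-scheme together with a relatively ample line bundle. Then every Hecke structure on $Y$ is induced by an $\mathcal R$-structure of finite level.*

**(c)** *Let $p>2$. Let $\mathcal X$ be an algebraic stack of finite type over $\Lambda$ with affine diagonal. Then every morphism $S\to\mathcal X$ with a Hecke structure factors through some $\mathcal B_n$, compatibly with that structure. The factorization is unique up to increasing $n$.*

**(d)** *Let $z\in S(k)$ and let $G_z:=\underline{\mathrm{Aut}}(D_z)$, an affine group scheme over $k$. The Hecke equivariant vector bundles on $C_z$ that extend to objects of $\mathrm{Coh}_H(S)$ form a tensor category equivalent to that of finite dimensional representations of $G_z$. The Hecke equivariant finite étale covers of $C_z$ correspond to the finite sets with a continuous action of $\mathrm{Aut}(D_z)$.*

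The last assertion says that the Igusa tower is the universal Hecke equivariant cover of a leaf.

The main step in proving these results concerns a single curve and can be stated without abelian varieties.

**1.5. Axioms.** A morphism $Y\to X$ of $\mathbb F_p$-schemes is *relatively perfect* if its relative Frobenius is an isomorphism. For a profinite set $P$, we write $\mathcal C(P,E)$ for the set of locally constant functions from $P$ to $E$.

Let $X$ be a smooth, connected, projective curve over an algebraically closed field $\Omega$ of characteristic $p$. Let $F$ be its function field. Let $v\in X(\Omega)$ and let $t$ be a uniformizer at $v$. Let $f:Y\to X$ be a morphism. Let $\tau_i:T_i\to Y$ be a collection of $X$-morphisms, where each $T_i$ is an inverse limit of finite étale $X$-schemes with surjective transition maps. We consider four axioms:

**(i)** $f$ is flat, quasi-affine, and relatively perfect;

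**(ii)** $Y_v=\mathrm{Spec}\,\mathcal C(P,\Omega)$ for a profinite set $P$;

**(iii)** the residue fields of $Y_F$ have transcendence degree over $F$ bounded by some integer $d$;

**(iv)** the union of the sets $\tau_i(T_{i,F})$ is dense in $Y_F$.

Let $L$ be a line bundle on $X$. A *family* in $L$ is a collection $s=(s_i)$ with $s_i\in H^0(T_i,L)$. At a point $w\in T_i$ above $v$, the section $s_i$ has an *$M$-jet* in $L_v/t^ML_v$. We call $s$ *continuous at $v$* if for every $M$ there is a function $\sigma_M\in\mathcal C(P,L_v/t^ML_v)$ such that this jet is $\sigma_M(\tau_i(w))$ for all $i$ and $w$.

**1.6. Basic Theorem B.** *Suppose that the axioms 1.5 (i) to (iv) hold. Let $s$ be a family in $L$ that is continuous at $v$. Then $s$ is rational, in the following sense. For every non-zero $Q_0\in\mathcal O(Y_F)$, there exist a non-zero $Q\in Q_0\mathcal O(Y_F)$ and $R\in H^0(Y_F,f^*L)$ such that*
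$$\tau_i^*(Q)\,s_i=\tau_i^*(R)\quad\text{for all } i.$$

**1.7. Example.** For $n\ge 2$, the Hopf algebra of $A[p^n]$ is a Hecke equivariant vector bundle that does not have level $n-1$. Indeed, at an ordinary point some automorphisms of $D$ are trivial on $D[p^{n-1}]$ but not on $D[p^n]$. Thus no single $\mathcal B_n$ suffices in Theorem A, even for $m=1$.

**1.8. Example.** Let $z$ be ordinary and let $\hat T$ be the Serre–Tate torus at $z$, the simplest of the formal Lie groups of [Va]. Then $G_z=T_p(\hat T)\rtimes\mathrm{GL}_g(\mathbb Z_p)$. The bundles in Corollary 1.4 (d) therefore correspond to finite dimensional vector spaces graded by $X^*(\hat T)\otimes\mathbb Q_p/\mathbb Z_p$, with a compatible smooth action of $\mathrm{GL}_g(\mathbb Z_p)$. In particular, Tannaka duality recovers $\hat T$ from the Hecke action.

**1.9. Earlier work and remaining problems.** The Hecke orbit theorem and the monodromy theorem of [CO] are inputs here, and we do not reprove them. They lead quickly to uniqueness in Theorem A and to its statement for subsheaves of sheaves with an $\mathcal R$-structure. They give no way to construct $c$ on an arbitrary equivariant sheaf. That construction is our main contribution. Related works treat invariant radical ideals of Lubin–Tate rings ([Ma], [Op]) and invariant line bundles on correspondences of curves ([Kr]).

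Theorem A is an analogue of the superrigidity of commensurators of Margulis [Mar]. Several ideas in the proof come from elsewhere:

- Deriving rigidity from the congruence subgroup property goes back to [BMS].
- Letting the stabilizer of a point act on its formal neighbourhood is Chai's local stabilizer principle [Ch2].
- Lemma 2.1 (b) is a relative form of the perfectness of Igusa varieties in [CS].
- Lemma 3.1 adapts the use of Frobenius for global generation, as in [Ke].
- Subsection 3.2 uses an interpolation determinant in the sense of Laurent [La].

We leave three questions open. The first is whether the extension hypothesis in Corollary 1.4 (d) is automatic. The other two are the case $g=1$ and the case of other Shimura varieties.

**1.10. On contents.** Section 2 collects what we need about $\mathcal R$, Hecke stable subsets, and supersingular points. Section 3 proves Theorem B and then Theorem A. Section 4 proves Corollary 1.4.

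## 2. Complements on Igusa varieties

Let $\mathcal I:=\mathcal R\times_{p_2,S}\tilde S$, with projections $f:\mathcal I\to S$ (induced by $p_1$) and $f':\mathcal I\to\tilde S$. The fibres $\mathcal I_z$ of $f$ and $\mathcal R_z$ of $p_1$ are Igusa varieties. The group $H$ acts on $\mathcal I$ over $S$ by
$$(z,\tilde z',\iota)h:=(z,\ \tilde z'h,\ \iota_h(\tilde z')\circ\iota).$$
The morphism $\mathcal I\to\mathcal R$ is Galois with group $K$. The Hecke correspondences give $S$-morphisms
$$\tau_h:\tilde S\to\mathcal I,\qquad \tilde z\mapsto(\pi(\tilde z),\ \tilde zh,\ \iota_h(\tilde z)).$$
We have $f'\tau_h=r_h$ and $\tau_h(\tilde z)h'=\tau_{hh'}(\tilde z)$. For $\kappa\in K$ we also have $\tau_h(\tilde z\kappa)=\tau_{\kappa h}(\tilde z)$.

**2.1. Lemma.** **(a)** *The line bundle $f^*\omega$ is ample. In particular, $f$ is quasi-affine.*

**(b)** *The morphism $f_k$ is relatively perfect. In particular, its geometric fibres are perfect, hence reduced.*

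**(c)** *The morphisms $p_1$, $p_2$, and $f$ are flat.*

*Proof:* The morphism $\mathcal I\to S\times_\Lambda S$ is affine. As $\omega$ depends only on $D$, the pullback of the ample bundle $\omega\boxtimes\omega$ is $f^*\omega^2$. This proves (a).

For (b) and (c) it suffices to treat $p_1$. Let $T$ be an $S_k$-scheme. A $T$-point of $\mathcal R_k$ over $S_k$ is a principally polarized abelian scheme $A'$ over $T$ with a level structure and an isomorphism $D_T\to A'[p^\infty]$. A $T$-point of the Frobenius twist of $\mathcal R_k$ is the same kind of object, with $D_T$ replaced by $D_T^{(p)}$ and the roots of unity by their $p$-th powers. The relative Frobenius sends $A'$ to $A'^{(p)}$.

Given a quasi-isogeny from $A'[p^\infty]$ to a $p$-divisible group $D'$, there is a unique $p$-power quasi-isogeny of abelian schemes with source $A'$ that induces it. Suppose that $D'$ is principally quasi-polarized and that the quasi-isogeny respects quasi-polarizations up to a power of $p$. Then the target is principally polarized. This operation is reversible. The relative Frobenius is this operation for the isogeny $D_T\to D_T^{(p)}$, so it is bijective on $T$-points. This proves (b).

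A relatively perfect morphism to a regular scheme is flat (Gabber; see [Ka, Prop. 5.2]). Thus $p_1$ is flat modulo $p$. Moreover, $p_1$ is formally étale by the Serre–Tate theorem.

Write $p_1$ locally as a ring homomorphism $B_0\to B$. The cotangent complex of $B_0/p\to B/p$ vanishes, as Frobenius induces on it both an isomorphism and the zero map. Hence $B/p$ has a flat lift $B'$ over $B_0$. Formal smoothness gives a $B_0$-homomorphism $B\to B'$ that is the identity modulo $p$. It is surjective. By flatness of $B'$, its kernel $\mathfrak a$ satisfies $\mathfrak a=p\mathfrak a$. So $\mathfrak a=0$ and (c) holds. $\square$

**2.2. Known results.** Let $z\in S(k)$ and let $\tilde z\in\tilde S(k)$ lie above it. We use the following three theorems.

**(i)** The leaf $C_z$ is a smooth, locally closed subvariety of $S_k$, finite if $z$ is supersingular. The scheme $\mathcal R_z$ is a pro-finite étale torsor under $\mathrm{Aut}(D_z)$ over the perfection of $C_z$. See [Oo], [CO, Sect. 5], and [CS, Sect. 4.3].

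**(ii)** If $z$ is not supersingular, then $C_z$ is irreducible for every level $N$, and the torsor in (i) has full monodromy. Thus $\mathcal R_z$ is irreducible. See [CO].

**(iii)** The Hecke orbit $\pi(\tilde zH)$ is Zariski dense in $C_z$. See [Ch2, Thm. 13.1], and [DH] for Shimura varieties of Hodge type.

Let now $x\in S(k)$ be supersingular and let $\tilde x$ lie above it. Let $I$ be the $\mathbb Q$-group of self quasi-isogenies of $A_x$ that preserve the polarization. It is simply connected of type $C_g$, the group $I(\mathbb R)$ is compact, and $I(\mathbb A_f^p)=H$. The group $J:=\mathrm{Aut}(D_x)$ is compact and open in $I(\mathbb Q_p)$.

The stabilizer of $\tilde x$ in $H$ is
$$\Gamma:=I(\mathbb Q)\cap J,$$
and $\iota_\gamma(\tilde x)=\gamma^{-1}$ for $\gamma\in\Gamma$. By weak approximation, $\Gamma$ is dense in $J$. By (i), we have $\mathcal I_x=\mathrm{Spec}\,\mathcal C(P,k)$, where $P:=\mathcal I_x(k)$ is profinite.

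**2.3. Lemma.** *Let $z$ be a point of $S$ with values in an algebraically closed field $\Omega$. Then $\mathcal I_z$ has no closed $H$-stable subsets other than $\emptyset$ and $\mathcal I_z$.*

*Proof:* Choose $z_0\in S(k)$ with the same Newton polygon as $z$. There is a quasi-isogeny $D_{z_0}\otimes_k\Omega\to D_z$ that preserves quasi-polarizations. The operation used for Lemma 2.1 (b) gives an $H$-equivariant isomorphism $\mathcal I_z\cong\mathcal I_{z_0}\otimes_k\Omega$. So we can assume that $z$ is the base change of $z_0$. A closed $H$-stable subset of $\mathcal I_z$ is the preimage of a closed subset of $\mathcal R_z$.

Suppose that $z_0$ is supersingular. The space $\mathcal R_z$ does not depend on $\Omega$ and is a finite union of $J$-torsors, one for each point of $C_{z_0}$. By 2.2 (iii), the image of the orbit of $\tau_1(\tilde z_0)$ contains a $\Gamma$-orbit in each torsor. So this orbit is dense. Any other point $(z_0,\tilde z',\iota)$ becomes $\tau_1(\tilde z')$ under the equivariant isomorphism $\mathcal I_{z_0}\cong\mathcal I_{\pi(\tilde z')}$ defined by $\iota$. Thus all orbits are dense.

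Suppose that $z_0$ is not supersingular. The image $Y$ in $C_{z_0}\otimes_k\Omega$ of a non-empty closed $H$-stable subset is closed by 2.2 (i), and it is Hecke stable. It is defined over the function field of a $k$-variety $T$. Its closure in $C_{z_0}\times T$ is Hecke stable, since Hecke correspondences are finite étale.

If $Y$ were a proper subset, the fibre of this closure over a general point of $T(k)$ would contradict 2.2 (iii). Thus $Y=C_{z_0}\otimes_k\Omega$. As $\mathcal R_z$ is irreducible and integral over the leaf, its only closed subset that surjects onto the leaf is $\mathcal R_z$. $\square$

In particular, whether a geometric point $z$ lies in a given Hecke stable closed subset of $S$ depends only on the isomorphism class of $D_z$.

**2.4. Lemma (the identity principle).** *Let $\mathcal G$ be a quasi-coherent sheaf on $S$. Let $U\subseteq\mathcal I$ be open and let $u\in H^0(U,f^*\mathcal G)$. If $\tau_h^*u=0$ for all $h\in H$, then $u=0$. The same holds for $\mathcal I\times_S\mathcal I$ and the morphisms $(\tau_h,\tau_{h'})$.*

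*Proof:* As $f$ and $\pi$ are flat, the class of sheaves $\mathcal G$ for which the statement holds is closed under subsheaves, extensions, and filtered unions. By dévissage we can assume that $\mathcal G$ is the direct image of the residue field of a point of $S$. After a field extension, $u$ is then a function on an open subset of a geometric fibre $\mathcal I_z$.

This fibre is reduced. By Lemma 2.3, the rational points $\tau_h(\tilde z)$ are dense in it. So $u=0$. For the second statement, note that $\mathcal I_z\times\mathcal I_z$ is also reduced and that pairs of such points are dense in it. $\square$

**2.5. Lemma.** *Let $Y$ be a Hecke stable closed subset of $S_k$ of pure dimension $e$. Let $Z$ be an irreducible component of $Y$, and let $Z^*$ be its closure in the minimal compactification of $S_k$.*

**(a)** *The set $Z^*\setminus Z$ is empty or has dimension at most $e-2$.*

**(b)** *The variety $Z$ contains a supersingular point.*

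*Proof:* Let $Y'$ be the image of $Y$ in the coarse moduli space $\mathcal A_g$. For $1\le a\le g$, let $Y_a$ be the intersection of the closure of $Y'$ with the boundary stratum $\mathcal A_{g-a}$ of the minimal compactification. We first show that
$$B\times B'\in Y'\quad\text{for all } B\in Y_a(k) \text{ and } B'\in\mathcal A_a(k).\tag{2}$$

There is a principally polarized abelian variety $A'$ over $k((u))$ that lies in $Y'$ and has semistable reduction with abelian part $B$. Let $\tilde B$ over $k[[u]]$ be the abelian part of its Raynaud extension. Then $A'[p^\infty]$ has a self-dual filtration whose graded pieces are a multiplicative group, $\tilde B[p^\infty]$, and an étale group; see [FC, Chs. III and V].

Over an algebraically closed field, a principally quasi-polarized $p$-divisible group is determined by its polarized local-local part and its $p$-rank. Thus for ordinary $B'$, the geometric generic fibres of $A'$ and $\tilde B\times B'$ have isomorphic polarized $p$-divisible groups. So both lie in $Y'$. As $Y'$ is closed and ordinary points are dense in $\mathcal A_a$, we get (2).

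The product morphism $\mathcal A_{g-a}\times\mathcal A_a\to\mathcal A_g$ is quasi-finite. So (2) gives $\dim Y_a+a(a+1)/2\le e$ whenever $Y_a\neq\emptyset$.

It remains to exclude a non-empty $Y_1$ of dimension $e-1$. In that case some component of $Y$ consists of decomposable abelian varieties and has positive generic $p$-rank. Take a point $z$ of positive $p$-rank on this component and on no other. The irreducible leaf $C_z$ lies in the component. By 2.2 (ii), the $\ell$-adic monodromy of $C_z$ is $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ for $\ell\nmid pN$. So the geometric generic fibre of $A$ over $C_z$ is simple. This contradiction proves (a).

For (b), take $z\in Z(k)$ on no other component of $Y$. We can assume that $z$ is not supersingular. Then $Z$ contains the closure of $C_z$, which is Hecke stable. A minimal non-empty Hecke stable closed subset of this closure is a closed leaf $C_x$, by 2.2 (i) and (iii).

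The $p$-rank is constant on $C_x$ but not on $\{B\}\times\mathcal A_a$. So (2), applied to $C_x$, shows that $C_x$ is complete. Then $\mathcal R_x$ is both quasi-affine and universally closed over $k$, so $C_x$ is finite. A non-empty finite leaf cannot be irreducible at all levels. Thus $x$ is supersingular by 2.2 (ii). $\square$

**2.6. Lemma.** *Let $x$, $\Gamma$, and $J$ be as in Subsection 2.2. Let $E$ be a $\Lambda$-module of finite length. Then every homomorphism $\rho:\Gamma\to\mathrm{Aut}_\Lambda(E)$ extends to a locally constant homomorphism on $J$.*

*Proof:* Let $\Sigma$ be a finite non-empty set of primes different from $p$. Let $K^\Sigma:=\prod_{\ell\notin\Sigma\cup\{p\}}\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. Let $\Gamma_\Sigma$ be the group of elements of $\Gamma$ whose components outside $\Sigma\cup\{p\}$ lie in $K^\Sigma$. It is a cocompact lattice in $\prod_{\ell\in\Sigma}\mathrm{Sp}_{2g}(\mathbb Q_\ell)$, so it is finitely generated. As $k$ is algebraic over $\mathbb F_p$, the group $\mathrm{Aut}_\Lambda(E)$ is locally finite. Thus $\rho(\Gamma_\Sigma)$ is finite.

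The group $I$ has type $C_g$ and has rank $g\ge2$ at each prime of $\Sigma$. So its congruence kernel for $\Sigma\cup\{\infty\}$ is central, by Rapinchuk and Tomanov, and $I(\mathbb Q)$ has no proper non-central normal subgroups; see [PlR, Ch. 9]. As $\Sigma$ contains a finite place at which $I$ is isotropic, the congruence kernel is trivial [PR, Thms. 2 and 3]. By strong approximation, the profinite completion of $\Gamma_\Sigma$ is $J\times K^\Sigma$.

Hence $\rho|_{\Gamma_\Sigma}$ extends to a locally constant homomorphism $\rho_\Sigma$ on $J\times K^\Sigma$. If $\Sigma\subseteq\Sigma'$, then by density $\rho_\Sigma$ is the composite of $\rho_{\Sigma'}$ with the projection to $J\times K^{\Sigma'}$. So $\rho_\Sigma$ is trivial on each factor of $K^\Sigma$, and thus on $K^\Sigma$. Moreover, $\rho_\Sigma|_J$ does not depend on $\Sigma$. As $\Gamma=\bigcup_\Sigma\Gamma_\Sigma$, this is the required extension. $\square$

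## 3. The proofs of the Basic Theorems A and B

We will use the following remark. Let $O$ be a local artinian ring with residue field $\Omega$. If $B$ is a flat $O$-algebra with special fibre $\mathcal C(P,\Omega)$, then lifting idempotents gives an isomorphism $\mathcal C(P,O)\to B$. Thus, in the setting of Subsection 1.5, a section $u$ of $f^*L$ has an $M$-jet in $\mathcal C(P,L_v/t^ML_v)$. The value of this function at $\tau_i(w)$ is the $M$-jet of $\tau_i^*u$ at $w$.

The first lemma shows that a continuous family can be approximated to any order by sections of a line bundle whose degree does not depend on that order.

**3.1. Lemma.** *Suppose that the axioms 1.5 (i) and (ii) hold. Let $g_X$ be the genus of $X$ and let $\deg L\ge 2g_X$. Then for every $M$, the $M$-jets of the elements of $H^0(Y,f^*L)$ generate the $\mathcal O_{X,v}$-module $\mathcal C(P,L_v/t^ML_v)$.*

*Proof:* Trivialize $L$ near $v$. By Nakayama's lemma for the nilpotent ideal $(t)$, it suffices to show that every idempotent $\varepsilon\in\mathcal C(P,\Omega)$ is the restriction of a global section of $f^*L$.

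Let $\mathcal A:=f_*\mathcal O_Y$. As $f$ is quasi-affine, the image of the stalk $\mathcal A_v$ in $\mathcal C(P,\Omega)$ is an $\Omega$-subalgebra that separates points. So it is the whole ring. Thus $\varepsilon$ lifts to some $a\in H^0(X,\mathcal A(E))$, where $E$ is an effective divisor not containing $v$.

Let $q>\deg E$ be a power of $p$ and let $\Phi$ be the $q$-th power endomorphism of $X$. By relative perfectness and flat base change, $b\otimes y\mapsto by^q$ is an isomorphism $\Phi^*\mathcal A\to\mathcal A$. The projection formula gives
$$\Phi_*(\mathcal A(E))=\mathcal A\otimes\Phi_*\mathcal O_X(E).$$
Near $v$ we can write uniquely $a=\sum_{j=0}^{q-1}t^ja_j^q$ with $a_j\in\mathcal A_v$. Under the identification above, $a$ becomes $\sum_j a_j\otimes t^j$. On $Y_v$ we have $a_0^q=\varepsilon$, and therefore $a_0=\varepsilon$.

By Serre duality, $H^1(X,\mathcal Hom(\Phi_*\mathcal O_X(E),L(-v)))$ is dual to
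$$H^0\big(X,\ \mathcal O_X(E)\otimes(\Omega^1_X\otimes L^{-1}(v))^{q}\big).$$
This group vanishes, as the line bundle has degree at most $\deg E-q<0$. So every linear map between the fibres at $v$ of $\Phi_*\mathcal O_X(E)$ and $L$ lifts to a morphism of sheaves.

Choose $\lambda:\Phi_*\mathcal O_X(E)\to L$ whose fibre at $v$ sends $1$ to $1$ and sends $t^j$ to $0$ for $0<j<q$. Then $(1\otimes\lambda)(a)\in H^0(X,\mathcal A\otimes L)$ restricts to $\varepsilon$. $\square$

**3.2. Proof of the Basic Theorem B.** After twisting by an effective divisor away from $v$, we can assume that $\deg L\ge 2g_X$. We fix a basis of $L_F$.

Let $B:=\mathcal O(Y_F)$. Relative perfectness implies that $Y_F$ is reduced and that
$$B=\bigoplus_{j=0}^{q-1}t^jB^q\tag{3}$$
for every power $q$ of $p$. By axiom (iv), $B$ embeds into $\prod_i\mathcal O(T_{i,F})$. We compute in this product, which contains $s$.

**3.2.1. Approximation.** Fix an integer
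$$M>2(1+2^d)\deg L.\tag{4}$$
By continuity and Lemma 3.1, there are $u_1,\dots,u_r\in H^0(Y,f^*L)$ and $b_1,\dots,b_r\in\mathcal O_{X,v}$ with the following property. If $u:=\sum_j b_ju_j$, then $s-u$ vanishes to order at least $M$ at every point of every $T_i$ above $v$.

Let $u_0$ be a non-zero element of $H^0(X,L)$. Choose an effective divisor $E_0$ on $X$ such that $Q_0$ extends to a section of $f^*\mathcal O_X(E_0)$. Let $W_n\subseteq B$ be the $F$-span of the products of $Q_0$ with the monomials of degree $n$ in $u_0,\dots,u_r$.

The function $w(n):=\dim_FW_n$ is the Hilbert function of the reduced closure of the image of
$$(u_0:\dots:u_r):\{Q_0\ne0\}\to\mathbb P^r_F.$$
By axiom (iii), this closure has dimension at most $d$. Thus
$$\lim_{n\to\infty} w(2n)/w(n)\le 2^d.\tag{5}$$

**3.2.2. The determinant.** Let $q$ be a power of $p$. Suppose that the map $(Q,R)\mapsto Qs^q-R$ is injective on $W_q\oplus W_{2q}$.

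Put $a:=w(q)$ and $b:=w(2q)$. Choose bases $Q_1,\dots,Q_a$ of $W_q$ and $R_1,\dots,R_b$ of $W_{2q}$ that consist of products of $Q_0$ with monomials. The $Q_js^q$ and the $R_j$ are $F$-linearly independent families in $L':=L^{2q}(E_0)$.

They remain independent when we keep only a suitable finite set of indices $i$. For these indices, $s$, $Q_0$, and the $u_j$ are defined on finite quotients of the $T_i$. Let $T$ be the disjoint union of these quotients and let $\mathcal V$ be the direct image of $\mathcal O_T$ on $X$. Then
$$\Delta:=Q_1s^q\wedge\dots\wedge Q_as^q\wedge R_1\wedge\dots\wedge R_b$$
is a non-zero global section of $(\bigwedge^{a+b}\mathcal V)\otimes L'^{\,a+b}$.

The bundle $\mathcal V$ becomes trivial on a connected finite étale cover of $X$. Counting the zeros above $v$ of a non-zero coordinate of $\Delta$ on this cover gives
$$\mathrm{ord}_v(\Delta)\le(a+b)\deg L'.$$

On the other hand, each $Q_ju^q$ lies in $W_{2q}$. So $\Delta$ does not change if we replace each $Q_js^q$ by $Q_j(s^q-u^q)=Q_j(s-u)^q$. Each of these $a$ sections vanishes to order at least $Mq$ at $v$. Therefore
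$$Mq\,w(q)\le\big(w(q)+w(2q)\big)\big(2q\deg L+\deg E_0\big).$$
For large $q$, this contradicts (4) and (5).

**3.2.3. Extracting the root.** We obtain a non-zero pair $(Q,R')\in W_q\oplus W_{2q}$ with $Qs^q=R'$. Necessarily $Q\ne0$, and $Q\in Q_0B$. By (3) we can write
$$(Qs)^q=Q^{q-1}R'=\sum_{j=0}^{q-1}t^jy_j^q\quad\text{with } y_j\in B.$$
Each ring $\mathcal O(T_{i,F})$ is reduced and has a decomposition like (3). Comparing the terms with $j=0$ gives $Qs=y_0$. $\square$

**3.3. Families on $S$.** Let $\mathcal G$ be a coherent sheaf on $S$. A *family* in $\mathcal G$ is a collection $s=(s_h)_{h\in H}$ of elements of $H^0(\tilde S,\pi^*\mathcal G)$. It is *interpolated* on an open subset $U\subseteq\mathcal I$ if there is $u\in H^0(U,f^*\mathcal G)$ with $\tau_h^*u=s_h$ on $\tau_h^{-1}(U)$ for all $h$.

Let $x\in S(k)$ be supersingular, with maximal ideal $\mathfrak m$, and let $P=\mathcal I_x(k)$. We call $s$ *continuous at $x$* if for every $M$ there is $\sigma_M\in\mathcal C(P,\mathcal G_x/\mathfrak m^M\mathcal G_x)$ such that the $M$-jet of $s_h$ at $\tilde x$ is $\sigma_M(\tau_h(\tilde x))$, for all $h$ and all $\tilde x$ above $x$.

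By the remark at the start of this section, a global section $u$ of $f^*\mathcal G$ defines a continuous family $(\tau_h^*u)$, which we also denote by $u$. Continuity is preserved by sums, tensor products, and morphisms of sheaves.

If a continuous family in $\mathcal G$ takes values in a subsheaf $\mathcal G'$, then it is continuous as a family in $\mathcal G'$. Indeed, by the Artin–Rees lemma, each jet in $\mathcal G'$ is determined by a sufficiently high jet in $\mathcal G$.

**3.4. Proposition.** *Let $Z$ be as in Lemma 2.5, with generic point $\eta$, and let $x\in Z(k)$ be supersingular. Let $\mathcal G$ be a coherent sheaf on $S$ whose only associated point is $\eta$. Let $s$ be a family in $\mathcal G$ that is continuous at $x$. Then every open subset $U\subseteq\mathcal I$ that meets $\mathcal I_\eta$ contains an open subset that meets $\mathcal I_\eta$ and on which $s$ is interpolated.*

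*Proof:* We use induction on the length of $\mathcal G_\eta$. Note that local sections of $\pi^*\mathcal G$ are determined by their germs at the points above $\eta$.

*Length one.* Here $\mathcal G$ is a torsion-free module of rank one on the reduced variety $Z$. If $Z=\{x\}$, then $\sigma_1$ interpolates $s$. So assume that $e:=\dim Z\ge1$, and embed $\mathcal G$ into $\omega^a|_Z$ for some $a$.

Embed $Z^*$ in a projective space and intersect it with $e-1$ generic hyperplanes through $x$. These are defined over an algebraically closed extension $\Omega$ of $k$. By Lemma 2.5 (a), the intersection is a curve that avoids $Z^*\setminus Z$. It meets each proper closed $k$-subvariety of $Z$ in a finite set.

Let $X$ be the normalization of a component through $x$ and let $v\in X$ lie above $x$. Then $X$ is a projective curve with a morphism to $Z$ that sends its generic point to $\eta$.

Put $Y:=\mathcal I\times_SX$ and $T_h:=\tilde S\times_SX$, with the morphisms induced by $\tau_h$. We check the axioms 1.5.

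- Axiom (i) is Lemma 2.1.
- Axiom (ii) holds because $x$ is supersingular.
- Axiom (iii) holds with $d=\dim S$. Indeed, homomorphisms of $p$-divisible groups do not change under extensions of algebraically closed fields. So the residue field of a point of $\mathcal I$ is algebraic over that of its image in $S\times_\Lambda S$.
- Axiom (iv) follows from Lemma 2.3.

The pullback of $s$ is a family in $\omega^a|_X$ that is continuous at $v$.

Trivialize $\omega$ at $\eta$. As $\mathcal I_\eta$ is quasi-affine, there is a non-zero $Q_0\in\mathcal O(\mathcal I_\eta)$ with $\{Q_0\neq0\}\subseteq U$. Theorem B gives a relation $Qs=R$, where $Q$ and $R$ lie in $\mathcal O(\mathcal I_\eta)\otimes_{k(\eta)}F$ and $Q$ is a non-zero multiple of $Q_0$.

The family $s$ is defined over $k(\eta)$. Apply a $k(\eta)$-linear form $F\to k(\eta)$ that does not kill $Q$. We get a relation of the same kind with $Q,R\in\mathcal O(\mathcal I_\eta)$.

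Near a point of $\mathcal I_\eta$ where $Q\ne0$, the quotient $R/Q$ spreads out to a section of $f^*\mathcal G$ on an open subset of $U$. It agrees with $s$ above $\eta$, so it interpolates $s$.

*Greater length.* Choose an exact sequence $0\to\mathcal G'\to\mathcal G\to\mathcal G''\to0$ in which $\mathcal G''$ is torsion-free of rank one on $Z$. The image of $s$ in $\mathcal G''$ is interpolated by a section $u''$ on an open subset $U'\subseteq U$ that meets $\mathcal I_\eta$.

By Lemma 2.1 (a), we can assume that $U'$ is affine and of the form $\{Q\ne0\}$ with $Q\in H^0(\mathcal I,f^*\omega^a)$. Lift $u''$ to $u\in H^0(U',f^*\mathcal G)$. For some $n$, the section $Q^nu$ extends to a section $\tilde u$ over $\mathcal I$. The family
$$s':=Q^{n+1}s-Q\tilde u$$
is continuous at $x$.

Its image in $\mathcal G''\otimes\omega^{a(n+1)}$ is zero. Indeed, at a point of $\tilde S$ above $\eta$, either $\tau_h^*Q$ vanishes or $\tau_h$ maps the point into $U'$. So $s'$ is a continuous family in $\mathcal G'\otimes\omega^{a(n+1)}$. By induction, $s'$ is interpolated on an open subset of $U'$ that meets $\mathcal I_\eta$. As $Q$ is invertible there, so is $s$. $\square$

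**3.5. Proof of the Basic Theorem A.** Let $(\mathcal F,\theta)$ be an object of $\mathrm{Coh}_H(S)$. A morphism $c:f'^*\pi^*\mathcal F\to f^*\mathcal F$ over an open subset $U\subseteq\mathcal I$ is called *compatible* if $\tau_h^*c=\theta_h$ on $\tau_h^{-1}(U)$ for all $h$. By Lemma 2.4, there is at most one compatible morphism over each $U$. Thus compatible morphisms glue.

The proof has five parts. The first reduces to pure sheaves. The second shows that Hecke translates of a section form a continuous family. The third constructs $c$ on a small open subset, and the fourth extends it to $\mathcal I$. The fifth shows that $c$ is an $\mathcal R$-structure.

**3.5.1. Reduction to pure sheaves.** Suppose that $\mathcal F$ has a compatible morphism $c$ over $\mathcal I$ and that $\mathcal F'$ is a subobject in $\mathrm{Coh}_H(S)$. By Lemma 2.4, the induced map $f'^*\pi^*\mathcal F'\to f^*(\mathcal F/\mathcal F')$ is zero. As $f$ is flat, $c$ restricts to a compatible morphism for $\mathcal F'$.

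For general $\mathcal F$, let $\mathcal T_e\subseteq\mathcal F$ be the largest subsheaf with support of dimension at most $e$, and let $\mathfrak a_e$ be its annihilator. By the Artin–Rees lemma, $\mathfrak a_e^n\mathcal F\cap\mathcal T_e=0$ for large $n$. Let $\mathcal F_e$ be the quotient of $\mathcal F/\mathfrak a_e^n\mathcal F$ by its largest subsheaf with support of dimension less than $e$. All associated points of $\mathcal F_e$ have dimension $e$.

These constructions commute with étale base change, so $\mathcal F_e$ inherits a Hecke structure. The map $\mathcal F\to\bigoplus_e\mathcal F_e$ is injective. Indeed, a kernel with support of dimension $e$ would lie in $\mathcal T_e$, and so would embed into a subsheaf of $\mathcal F/\mathfrak a_e^n\mathcal F$ of smaller dimension.

So we can assume that $\mathcal F$ is pure. As $\omega$ has an $\mathcal R$-structure, we can twist by a power of $\omega$. Thus we can also assume that $\mathcal F$ is generated by global sections $e_1,\dots,e_r$.

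**3.5.2. Continuity.** Let $e\in H^0(S,\mathcal F)$ and let $x\in S(k)$ be supersingular. We show that the family $(h\cdot e)_{h\in H}$ is continuous at $x$.

Fix $\tilde x$ above $x$. Its stabilizer $\Gamma$ acts $\Lambda$-linearly on the module $\mathcal F_x/\mathfrak m^M\mathcal F_x$ of $M$-jets at $\tilde x$. By Lemma 2.6, this action extends to a locally constant action $\rho_M$ of $J$.

Write $H=\coprod_i\Gamma h_iK$. The points $x_i:=\pi(\tilde xh_i)$ are the finitely many points of $C_x$. Every point of $\mathcal R_x$ is uniquely of the form $(x,x_i,\iota_{h_i}(\tilde x)\circ j^{-1})$ with $j\in J$. Let $\sigma_M$ send this point to
$$\rho_M(j)\big(\text{the $M$-jet of $h_i\cdot e$ at }\tilde x\big).$$
We view $\sigma_M$ as a locally constant function on $P$.

Let $h=\gamma h_i\kappa$ with $\gamma\in\Gamma$ and $\kappa\in K$. Then $h\cdot e=\gamma\cdot(h_i\cdot e)$, and $\tau_h(\tilde x)$ maps to $(x,x_i,\iota_{h_i}(\tilde x)\circ\gamma^{-1})$. So the $M$-jet of $h\cdot e$ at $\tilde x$ is $\sigma_M(\tau_h(\tilde x))$.

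Any other point above $x$ is $\tilde x\kappa$ with $\kappa\in K$. The jet of $h\cdot e$ at $\tilde x\kappa$ is the jet of $\kappa h\cdot e$ at $\tilde x$, and $\tau_h(\tilde x\kappa)=\tau_{\kappa h}(\tilde x)$. This proves continuity.

**3.5.3. Local construction.** The support of $\mathcal F$ is Hecke stable and of pure dimension. Let $Z$ be a component, with generic point $\eta$. It contains a supersingular point by Lemma 2.5 (b).

Let $\mathcal G$ be the quotient of $\mathcal F$ by the subsheaf of sections that vanish at $\eta$. Its only associated point is $\eta$, and $\mathcal F=\mathcal G$ near $\eta$. Apply Proposition 3.4 successively to the images in $\mathcal G$ of the families $(h\cdot e_j)_h$. We get an open subset $U$ that meets $\mathcal I_\eta$ and sections $u_j\in H^0(U,f^*\mathcal F)$ with $\tau_h^*u_j=h\cdot e_j$.

Suppose that $\sum_j b_j\,f'^*e_j=0$ for local functions $b_j$ on $U$. Pulling back by $\tau_h$ and applying $\theta_h$ gives $\tau_h^*(\sum_j b_ju_j)=0$. So $\sum_j b_ju_j=0$ by Lemma 2.4. Thus $f'^*e_j\mapsto u_j$ defines a compatible morphism over $U$.

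**3.5.4. Extension.** Let $U$ now be the largest open subset of $\mathcal I$ that carries a compatible morphism $c$. Write $r_h$ also for the action of $h$ on $\mathcal I$. By (1), the morphism $r_h^*c\circ f'^*\theta_h^{-1}$ is compatible over $r_h^{-1}(U)$. So $U$ is $H$-stable.

By Lemma 2.3, $U=f^{-1}(S_0)$ for a subset $S_0\subseteq S$. This subset is open, because $\pi^{-1}(S_0)=\tau_1^{-1}(U)$ is open. By 3.5.3, it contains all associated points of $\mathcal F$.

Let $j:S_0\to S$ be the inclusion. Then $\mathcal F\subseteq j_*j^*\mathcal F$. By flat base change, $c$ defines a morphism $f'^*\pi^*\mathcal F\to f^*j_*j^*\mathcal F$ over all of $\mathcal I$. Its pullback by $\tau_h$ is $\theta_h$, which takes values in $\pi^*\mathcal F$.

Lemma 2.4, applied to $(j_*j^*\mathcal F)/\mathcal F$, shows that this morphism takes values in $f^*\mathcal F$. Thus $U=\mathcal I$.

**3.5.5. Descent.** Every object $\mathcal F$ of $\mathrm{Coh}_H(S)$ now has a unique compatible morphism $c$ over $\mathcal I$. By uniqueness, $c$ is $K$-invariant. So it descends to a morphism $c:p_2^*\mathcal F\to p_1^*\mathcal F$ over $\mathcal R$.

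Consider the identity $c(\iota')=c(\iota)\circ c(\iota'\circ\iota^{-1})$. It can be checked after the faithfully flat base change to $\mathcal I\times_S\mathcal I$. Its pullback by $(\tau_h,\tau_{h'})$ is $\theta_{h'}=\theta_h\circ r_h^*\theta_{h^{-1}h'}$, which is (1). So the identity holds by Lemma 2.4. Also $c(\mathrm{id})=\theta_1=\mathrm{id}$.

Thus $c$ is an $\mathcal R$-structure, and it is the only one that induces $\theta$. As $\mathcal R=\varprojlim\mathcal R_n$ with affine transition maps, both $c$ and these two identities descend to $\mathcal R_n$ for large $n$. This proves (a).

Let $\phi:\mathcal F\to\mathcal F'$ respect Hecke structures. Then $c'\circ p_2^*\phi-p_1^*\phi\circ c$ is killed by all $\tau_h^*$, so it is zero. The converse is clear. This proves (b).

The last equality also holds over $\mathcal R_n$ for large $n$. Therefore (c) follows from (a), (b), and smooth descent along $S\to\mathcal B_n$. $\square$

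## 4. Applications to quotients and to Traverso strata

We prove Corollary 1.4. By uniqueness in Theorem A, the $\mathcal R$-structure on a tensor product is the tensor product of the $\mathcal R$-structures.

**4.1. On 1.4 (a) and (b).** If $Y$ is Hecke stable, its ideal is a subobject of $\mathcal O_S$ in $\mathrm{Coh}_H(S)$. So $p_1^{-1}(Y)=p_2^{-1}(Y)$ in $\mathcal R$. As the ideals are finitely generated, equality holds in some $\mathcal R_n$. The converse follows by pulling back along the $\tau_h$.

Let $y:Y\to S$ be projective, with a relatively ample line bundle $\mathcal L$ and a Hecke structure on the pair. A finite $Y$ is the case $\mathcal L=\mathcal O_Y$. Each $y_*\mathcal L^a$ is an object of $\mathrm{Coh}_H(S)$, and multiplication respects the Hecke structures.

By Theorem A, the graded algebra $\bigoplus_a y_*\mathcal L^a$ has an $\mathcal R$-structure. Taking Proj gives one on $(Y,\mathcal L)$. It has finite level because the pair is finitely presented. $\square$

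**4.2. On 1.4 (c).** Let $\alpha:S\to\mathcal X$ have a Hecke structure. Then $\alpha^*$ is a tensor functor from $\mathrm{Coh}(\mathcal X)$ to $\mathrm{Coh}_H(S)$. Theorem A gives a unique isomorphism of tensor functors $(\alpha p_2)^*\to(\alpha p_1)^*$ that induces the Hecke structure. It extends to quasi-coherent sheaves by filtered colimits.

As $\mathcal X$ is quasi-compact with affine diagonal, isomorphisms between morphisms from a scheme to $\mathcal X$ correspond bijectively to isomorphisms between their pullback tensor functors; see [Lu, Thm. 5.11] and [HR]. We obtain a unique isomorphism $\alpha p_2\cong\alpha p_1$ over $\mathcal R$ that induces the Hecke structure. It satisfies the cocycle condition.

The diagonal of $\mathcal X$ is finitely presented, so this descent datum is defined over some $\mathcal R_n$, uniquely up to increasing $n$. Hence $\alpha$ descends to $\mathcal B_n$. $\square$

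**4.3. On 1.4 (d).** Put $C:=C_z$ and let $\bar C$ be its reduced closure in $S$. The subschemes $p_1^{-1}(C)$ and $p_2^{-1}(C)$ have the same points. They are reduced by Lemma 2.1, so they coincide and form a groupoid on $C$. The same holds for $\bar C$.

By 2.2 (i), the morphism $\mathcal R_z\to C$ is faithfully flat. It is therefore an fpqc torsor under $G_z$. By descent, the fibre at $z$ gives a tensor equivalence between coherent sheaves on $C$ with an $\mathcal R$-structure and finite dimensional representations of $G_z$.

By Lemma 2.4, the functor from these sheaves to Hecke equivariant bundles on $C$ is fully faithful. By Theorem A, its essential image contains every bundle that extends to an object of $\mathrm{Coh}_H(S)$.

Conversely, let $\mathcal E$ on $C$ have an $\mathcal R$-structure and let $j:C\to\bar C$ be the inclusion. By flat base change, $j_*\mathcal E$ has an $\mathcal R$-structure $c$. For a coherent subsheaf $\mathcal G\subseteq j_*\mathcal E$, let $\mathcal G^\circ$ be the sheaf of local sections $e$ with $c(p_2^*e)\in p_1^*\mathcal G$.

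Restricting to the identity section shows that $\mathcal G^\circ\subseteq\mathcal G$, so $\mathcal G^\circ$ is coherent. It is stable under $c$ by the cocycle condition and flatness. As $p_2$ is quasi-compact, the sheaves $\mathcal G^\circ$ exhaust $j_*\mathcal E$. So one of them extends $\mathcal E$. This proves the first assertion.

Let $C'\to C$ be a Hecke equivariant finite étale cover. The normalization of $\bar C$ in $C'$ is a finite $S$-scheme. It has a Hecke structure, because normalization commutes with étale base change. By 4.1, the cover $C'$ has an $\mathcal R$-structure.

Under the equivalence above, such covers correspond to finite sets with an action of $G_z$. The group of connected components of $G_z$ is the profinite group $\mathrm{Aut}(D_z)$. This proves the second assertion. $\square$
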